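\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Jain States, Cluster Fields and Parent Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a local parent Hamiltonian for Jain's composite fermion states at filling $\nu=2/(2p+1)$, projected to the lowest Landau level. These include the fermionic state at $2/5$ and the bosonic state at $2/3$. The Hamiltonian is an explicit sum of pseudopotentials of fixed range, each involving at most eight particles. The Jain state is its only densest zero mode on the sphere, for every even particle number $N\ge4$. This refutes the expectation of [Sreejith~G.J., Fremling~M., Jeon~G.S., Jain~J.K., \textit{Phys. Rev.~B} \textbf{98} (2018), 235139] that no such Hamiltonian exists. We also show that the edge zero modes are exactly those of composite fermion theory. The proofs rest on bosonization formulae for cluster operators.
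\end{abstract}

\noindent{\it Mathematics Subject Classification:} 81V70; 17B69; 05E05

\section{Introduction}

In this paper we determine the zero modes of a Hamiltonian for the fractional quantum Hall effect. By comparing $q$-dimensions in the CKP hierarchy, van de Leur, Orlov and Shiota \cite{LOS} found that the currents of a symplectic boson generate only part of its Fock space. They recovered the rest by dividing the field by the vertex operator of its own current. Both steps have analogues in our count of the zero modes.

Each of the Laughlin, Moore--Read and Read--Rezayi states is the only densest zero mode of a local interaction in the lowest Landau level \cite{Hal,RR}. Such an interaction is called a parent Hamiltonian. For Jain's states \cite{Jain}, which describe most of the observed fractions, parent Hamiltonians are known before the projection to the lowest Landau level \cite{BONS,RM}. To our knowledge none was known for any projected Jain state other than Laughlin's. The projected states do obey clustering conditions \cite{RBH}, but at $\nu=2/3$ and $2/5$ the Gaffnian \cite{Gaf} obeys them too, at the same flux. Sreejith, Fremling, Jeon and Jain \cite{SFJJ} studied the simplest case, bosons at $\nu=2/3$. They showed by computation that interactions of up to four particles do not suffice, and speculated that the same holds for any number of particles.

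We shall show that eight particles suffice, for every $\nu=2/(2p+1)$ and for both of the usual projections. In Section~\ref{sec:cf} we write the Jain states as correlators of vertex operators, as in \cite{HCJV}. The Hamiltonian is given by \eqref{H}, and the main result is Theorem~\ref{main}. In Section~\ref{sec:cluster} we introduce four fields, which remove clusters of one, two, three and four particles. After division by the vertex operator of the charge current, their mutual exponents \eqref{kappa} are nonnegative and independent of $p$. This gives the bound \eqref{bound} on the $q$-dimension of the space of zero modes. In Section~\ref{sec:zero} we show that the bound is attained at the lowest angular momentum, and for all edge states (Theorem~\ref{edge}). A few small determinants are evaluated in the Appendix.

The separation of the charge sector of a Hall state goes back to Moore and Read \cite{MR}. Filtrations by clusters are due to Feigin and Stoyanovsky \cite{FS}, and were applied to the Read--Rezayi states in \cite{AKS}. We do not treat Jain states with three or more filled levels, and we make no claim about a spectral gap.

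\section{Composite fermion states}\label{sec:cf}

In this section we define the states, find their behaviour when several particles meet, and turn this behaviour into a Hamiltonian.

\subsection{Projected wave functions}

Fix an integer $p\ge1$ and put $\nu=2/(2p+1)$. A state of $N$ particles in the lowest Landau level of the plane is a polynomial $F(z_1,\dots,z_N)$, the Gaussian factor being omitted. We take $F$ symmetric for odd $p$ and antisymmetric for even $p$. The states on the sphere with $N_\phi$ flux quanta are those of degree at most $N_\phi$ in each variable. The group $SU(2)$ acts on them by
\[
F\mapsto \prod_i(cz_i+d)^{N_\phi}\,F\left(\frac{az_1+b}{cz_1+d},\dots,\frac{az_N+b}{cz_N+d}\right),
\]
and a homogeneous $F$ has $L_z=\deg F-NN_\phi/2$.

Let $\Delta=\prod_{i<k}(z_i-z_k)$, and let $\Delta_S$ be the same product over a subset $S\subset\{1,\dots,N\}$. Jain's prescription is to multiply a Slater determinant by $\Delta^p$ and to project. Up to constant factors, the orbitals of the first two Landau levels then become the operators $z^k$ and $z^k\partial_z$, acting on $\Delta^p$; see \cite{JainBook}.

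To write the result we use a Hafnian with loops. Fix $\lambda\ge0$ and put
\begin{equation}\label{L}
L_S=\sum\ \prod_{\{i\}}\Bigg(\sum_{\substack{1\le k\le N\\ k\ne i}}\frac1{z_i-z_k}\Bigg)\prod_{\{i,k\}}\frac{\lambda}{(z_i-z_k)^2},
\end{equation}
where the outer sum is over the partitions of $S$ into singletons $\{i\}$ and pairs $\{i,k\}$. For orbitals $\varphi_k=f_k(z)+g_k(z)y$, with polynomials $f_k$ and $g_k$, define
\begin{equation}\label{bracket}
[\varphi_1,\dots,\varphi_N]=\Delta^p\det\big(\varphi_k(z_i,y_i)\big)\Big|_{\prod_{i\in S}y_i\,\to\,L_S}.
\end{equation}
For $\lambda=1/p$ we have $\big(\prod_{i\in S}\partial_{z_i}\big)\Delta^p=p^{|S|}\Delta^pL_S$, so \eqref{bracket} is the orthogonal projection. For $\lambda=0$ it is the projection of Jain and Kamilla \cite{JK}. Everything below holds for all $\lambda\ge0$. We denote by $M_N$ the span of the states \eqref{bracket}.

The compact state with $a$ particles in the first level and $b$ in the second, $a+b=N$, is
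\begin{equation}\label{compact}
\Psi_{a,b}=\Delta^p\sum_{|S|=b}\sgn(S)\,\Delta_{S^c}\Delta_SL_S=\pm\big[1,z,\dots,z^{a-1},y,zy,\dots,z^{b-1}y\big].
\end{equation}
Here $\sgn(S)$ is $-1$ raised to the number of pairs $i<k$ with $i\in S$, $k\notin S$. Each term is a polynomial. Indeed, $L_S$ has a double pole at $z_i=z_k$ only if $i,k\in S$, and then $\Delta^p\Delta_S$ cancels it.

Define the {\it level} of a homogeneous state by
\begin{equation}\label{level}
h(F)=\deg F-\frac{N^2}{2\nu}+\frac{(p+2)N}2 .
\end{equation}
The degree of $\Psi_{a,b}$ is $p\binom N2+\binom a2+\binom b2-b$, so
\begin{equation}\label{hab}
h(\Psi_{a,b})=\frac{\delta(\delta-2)}4,\qquad \delta=b-a .
\end{equation}
For given $N$ this is least when $\delta\in\{0,1,2\}$. We call such pairs $(a,b)$ {\it minimal}. For $j\ge2$ let $K_j$ be the span of the $\Psi_{a,b}$ with $(a,b)$ minimal and $a+b=j$. Its elements have degree
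\begin{equation}\label{dj}
d_j=p\binom j2+\left\lfloor\frac{j^2}4\right\rfloor-j ,
\end{equation}
that is, level $0$ for even $j$ and level $-\frac14$ for odd $j$.

On the sphere the Jain state has $N=2m$ particles and flux
\begin{equation}\label{flux}
N_\phi=p(N-1)+m-2=\frac N\nu-p-2 .
\end{equation}
The two filled levels contain $m-1$ and $m+1$ orbitals. After the orthogonal projection these span the differential operators of order at most one which map polynomials of degree $\le p(N-1)$ to polynomials of degree $\le N_\phi$; see \cite{JainBook,JK}. For either projection the Jain state is
\begin{equation}\label{sphere}
\Phi_N=\big[1,\dots,z^{m-2},\,y,\dots,z^{m-1}y,\,z^my-(N-1)z^{m-1}\big]=\pm\Psi_{m-1,m+1}\pm(N-1)\Psi_{m,m}.
\end{equation}
As $z_1\to\infty$, every orbital in \eqref{sphere} contributes $O(z_1^{m-2})$, so $\Phi_N$ does have degree at most $N_\phi$ in $z_1$. In $\Psi_{m,m}$ only the orbital $z^{m-1}$ grows faster, and therefore
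\begin{equation}\label{top}
\Psi_{m,m}=\pm z_1^{N_\phi+1}\,\Psi_{m-1,m}(z_2,\dots,z_N)+O\big(z_1^{N_\phi}\big).
\end{equation}

A projection may destroy a state or make two states proportional. We shall need the following fact, which is checked in the Appendix.

\begin{lemma}\label{small}
The states $\Psi_{1,1}$ and $\Psi_{1,2}$ are nonzero, and $\Psi_{0,2}=\beta\Psi_{1,1}$ for a constant $\beta$. The states $\Psi_{2,2}$ and $\Psi_{1,3}$ are linearly independent.
\end{lemma}

\subsection{Bosonization formulae}\label{sec:bos}

Give $\CC^3$, with basis $\epsilon_1,\epsilon_2,\epsilon_3$, the bilinear form with matrix
\[
\begin{pmatrix}p+1&p&1\\ p&p+1&1\\ 1&1&\lambda\end{pmatrix}.
\]
We write $\gamma=(a,b)$ for $a\epsilon_1+b\epsilon_2$. The Fock space is $\bigoplus_{\gamma\in\mathbb Z^2}\CC[t]\,e^\gamma$, where $t=(t_{r,k})$, $r=1,2,3$, $k\ge1$. Its vacuum is $|0\rangle=e^0$, and we put $e^{(a,b)}e^{(a',b')}=(-1)^{ba'}e^{(a+a',b+b')}$. For $\mu\in\CC^3$ and $k>0$ the currents are
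\[
J^\mu_{-k}=k\sum_r\mu_rt_{r,k},\qquad J^\mu_k=\sum_r\langle\mu,\epsilon_r\rangle\frac{\partial}{\partial t_{r,k}},\qquad J^\mu_0=\langle\mu,\gamma\rangle\ \text{ on }\CC[t]\,e^\gamma .
\]
Introduce the fields
\[
V_\gamma(z)=e^\gamma z^{J_0^\gamma}\exp\left(\sum_{k>0}\frac{z^k}kJ^\gamma_{-k}\right)\exp\left(-\sum_{k>0}\frac{z^{-k}}kJ^\gamma_k\right),\qquad I(z)=\sum_{k\in\mathbb Z}J^{\epsilon_3}_kz^{-k-1}.
\]
As usual,
\begin{equation}\label{ope}
V_\gamma(z)V_{\gamma'}(w)=(-1)^{ba'}(z-w)^{\langle\gamma,\gamma'\rangle}\,{:}V_\gamma(z)V_{\gamma'}(w){:}\,,
\end{equation}
where the normally ordered product is symmetric and equals $V_{\gamma+\gamma'}(w)$ at $z=w$. The contraction of $I(z)$ with $V_{a,b}(w)$ is $(a+b)/(z-w)$, and that with $I(w)$ is $\lambda/(z-w)^2$.

The particle field is
\begin{equation}\label{psi}
\psi(z)=V_{1,0}(z)+{:}I(z)V_{0,1}(z){:}\,.
\end{equation}
This is a variant of the representation in \cite{HCJV}. By Wick's theorem
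\begin{equation}\label{wick}
\psi(z_1)\cdots\psi(z_N)=\Delta^p\sum_S\sgn(S)\,\Delta_{S^c}\Delta_S\sum_{T\subset S}L_{S\setminus T}\,
{:}\prod_{i\in T}I(z_i)\prod_{i\notin S}V_{1,0}(z_i)\prod_{i\in S}V_{0,1}(z_i){:}\,.
\end{equation}

Let $P$ be a polynomial in two sequences of variables, indexed by $k\ge1$ and of weight $k$. Let $\langle a,b;P|$ be the functional which takes the component of $e^{(a,b)}$, applies $P(\partial/\partial t_{1,k};\partial/\partial t_{2,k})$ and sets $t=0$. Then
\begin{equation}\label{matrix}
\langle a,b;P|\,{:}\prod_rV_{a_r,b_r}(w_r){:}\,|0\rangle=P\Big(\sum_ra_rw_r^k\,;\ \sum_rb_rw_r^k\Big)
\end{equation}
if $\sum_r(a_r,b_r)=(a,b)$, and the left-hand side is zero otherwise. Only the terms of \eqref{wick} with $T=\varnothing$ contribute to
\[
\Psi^P_{a,b}=\langle a,b;P|\,\psi(z_1)\cdots\psi(z_N)\,|0\rangle .
\]
So $\Psi^P_{a,b}$ is the sum \eqref{compact}, with each term multiplied by $P$ evaluated at the power sums of the variables in $S^c$ and in $S$. An antisymmetric polynomial is a Vandermonde product times a symmetric one. Hence the $\Psi^P_{a,b}$ span $M_N$.

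Now let $j$ particles approach a point $w$. In \eqref{wick} the terms with $T\ne\varnothing$ have higher degree than the term with $T=\varnothing$ and the same $S$. By \eqref{hab} we get
\begin{equation}\label{cluster}
\psi(w+u_1)\cdots\psi(w+u_j)=\sum_{\substack{a+b=j\\ (a,b)\ \mathrm{minimal}}}\Psi_{a,b}(u)\,V_{a,b}(w)+\big(\text{terms of degree}>d_j\text{ in }u\big).
\end{equation}

Finally we separate the charge. For $\gamma=(a,b)$ put $j=a+b$ and $\delta=b-a$. Then
\begin{equation}\label{split}
\langle\gamma,\gamma'\rangle=\frac{jj'}\nu+\frac{\delta\delta'}2 .
\end{equation}
Thus $V_\gamma$ is a vertex operator of the charge current $J^{\epsilon_1+\epsilon_2}$, depending only on $j$, times a neutral field which commutes with that current. This is the analogue of the factorization $\phi=V_-\theta V_+$ of \cite{LOS}. In a correlator, removing the charge factors means dividing by $(w-w')^{jj'/\nu}$ for each pair of fields.

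\subsection{The Hamiltonian}

Equation \eqref{cluster} suggests the following condition on a state $F$.

\begin{itemize}
\item[$(\mathrm C_j)$] {\it For every $w\in\CC$, the polynomial $F(w+u_1,\dots,w+u_j,z_{j+1},\dots,z_N)$ has no terms of degree less than $d_j$ in $u$, and its part of degree $d_j$ lies in $K_j\otimes\CC[z_{j+1},\dots,z_N]$.}
\end{itemize}

Let $\cZ_N$ be the space of states which satisfy $(\mathrm C_j)$ for $2\le j\le\min(8,N)$. It is graded by the degree, and \eqref{cluster} gives
\begin{equation}\label{incl}
M_N\subset\cZ_N .
\end{equation}

A local change of coordinate, or multiplication by a nonvanishing function, multiplies the lowest term in $u$ by a nonzero scalar. So the $j$-particle states satisfying $(\mathrm C_j)$ form a subspace which is invariant under the symmetries of the plane, respectively of the sphere. Let $P_j$ be the orthogonal projector onto its orthogonal complement.

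In both geometries the $j$-particle space is a sum of multiplets. Each is generated by a homogeneous, translation invariant polynomial $f$, whose degree is the relative angular momentum. The multiplet satisfies $(\mathrm C_j)$ exactly when $\deg f>d_j$ or $f\in K_j$. Hence $P_j$ is a $j$-body pseudopotential in the sense of \cite{Hal,SRC}. {\it It gives energy one to the $j$-particle states of relative angular momentum at most $d_j$ which are orthogonal to the multiplets generated by elements of $K_j$.} We define
\begin{equation}\label{H}
H=\sum_{j=2}^8\ \sum_{i_1<\dots<i_j}P_j^{(i_1,\dots,i_j)},
\end{equation}
where the superscript names the particles acted on. The ranges $d_2,\dots,d_8$ do not depend on $N$. They are
\[
0,\,2,\,6,\,11,\,18,\,26,\,36\quad\text{for }\nu=\tfrac23,\qquad 1,\,5,\,12,\,21,\,33,\,47,\,64\quad\text{for }\nu=\tfrac25 .
\]
All terms of \eqref{H} are nonnegative. So the polynomial zero modes in the plane form the space $\cZ_N$. The zero modes on the sphere are the elements of $\cZ_N$ of degree at most $N_\phi$ in each variable.

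\begin{theorem}\label{main}
Let $p\ge1$, $\lambda\ge0$ and $N\ge3$.
\begin{itemize}
\item[$(a)$] On the sphere, $H$ has no zero modes if $N_\phi<N/\nu-p-2$. If $N$ is even and $N_\phi=N/\nu-p-2$, the space of zero modes is one-dimensional and is spanned by the Jain state $\Phi_N$.
\item[$(b)$] In the plane, the least degree of a zero mode is $d_N$, and the zero modes of this degree form the space $K_N$. Its dimension is one for odd $N$ and two for even $N$.
\end{itemize}
\end{theorem}

The proof is completed in Subsection~\ref{sec:dense}.

\section{Cluster fields}\label{sec:cluster}

In this section we bound the size of $\cZ_N$. An element of $\cZ_N$ is not known to be a correlator of the field $\psi$. So we may use only those identities between fields which follow from the conditions $(\mathrm C_j)$.

\subsection{Contact operators}

Let $\ell$ be a linear functional on the homogeneous polynomials of degree $d$ in $u_1,\dots,u_j$, extended by zero to the other degrees. It defines a $j$-body {\it contact operator} of order $d$,
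\[
Y(w)F=\ell\big(F(w+u_1,\dots,w+u_j,z_{j+1},\dots,z_N)\big),
\]
and a field
\[
\widehat Y(w)=\ell\big(\psi(w+u_1)\cdots\psi(w+u_j)\big).
\]
The conditions on the remaining variables are unaffected, so $Y(w)$ maps $\cZ_N$ to $\CC[w]\otimes\cZ_{N-j}$. An $i$-body and a $j$-body operator commute up to the sign $(-1)^{(p+1)ij}$.

\begin{lemma}\label{transfer}
Let $2\le j\le8$. A $j$-body contact operator of order less than $d_j$ vanishes on $\cZ_N$. If the order is $d_j$, its field is a linear combination of the $V_{a,b}$ with $(a,b)$ minimal and $a+b=j$, and this field determines its action on $\cZ_N$.
\end{lemma}

\begin{proof}
The first claim is part of $(\mathrm C_j)$. At order $d_j$, condition $(\mathrm C_j)$ shows that the action depends only on the numbers $\ell(\Psi_{a,b})$ with $(a,b)$ minimal. By \eqref{cluster} these are the coefficients of the linearly independent fields $V_{a,b}$ in $\widehat Y$.
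\end{proof}

Let $Y_1(w)$ be the substitution $z_1=w$. It has order zero, and we put $d_1=0$. By Lemma~\ref{small} and \eqref{cluster} we can choose $j$-body operators $Y_j$ of order $d_j$, $j=2,3,4$, so that
\begin{equation}\label{Y}
\widehat Y_1=V_{1,0}+{:}IV_{0,1}{:}\,,\qquad \widehat Y_2=V_{1,1}+\beta V_{0,2},\qquad \widehat Y_3=V_{1,2},\qquad \widehat Y_4=V_{1,3}.
\end{equation}
Note that $\widehat Y_j$ is $V_{1,j-1}$, plus possibly a term with larger $\delta$.

\subsection{Fusion relations of the $Y_j$}

Let $1\le i\le j\le4$. The coefficient of $x^l$ in $Y_i(w+x)Y_j(w)$ is an $(i+j)$-body contact operator of order $d_i+d_j+l$. Since $i+j\le8$, Lemma~\ref{transfer} shows that it vanishes on $\cZ_N$ when $l$ is less than
\[
l_{ij}=d_{i+j}-d_i-d_j .
\]
From \eqref{dj},
\begin{equation}\label{lij}
(l_{ij})=\begin{pmatrix}
p-1&2p&3p+1&4p+1\\
2p&4p+2&6p+3&8p+4\\
3p+1&6p+3&9p+5&12p+6\\
4p+1&8p+4&12p+6&16p+8
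\end{pmatrix}.
\end{equation}
We denote the coefficient of $x^{l_{ij}}$ by $[Y_iY_j](w)$.

\begin{lemma}\label{fusion}
As operators on $\cZ_N$,
\begin{gather}
[Y_1Y_1]\in\CC Y_2,\qquad [Y_1Y_2]\in\CC Y_3,\qquad [Y_1Y_3]\in\CC[Y_2Y_2]+\CC Y_4,\label{f1}\\
[Y_1Y_4]\in\CC[Y_2Y_3],\qquad [Y_2Y_4]\in\CC[Y_3Y_3],\label{f2}\\
[Y_3Y_4]=0,\qquad [Y_4Y_4]=0.\label{f3}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{transfer} it suffices to compare fields, and only minimal $V_{a,b}$ can occur.

For two and three particles, \eqref{cluster} and Lemma~\ref{small} show that every such field is a multiple of $\widehat Y_2$, respectively $\widehat Y_3$.

For four particles the minimal fields are $V_{2,2}$ and $V_{1,3}=\widehat Y_4$. We have $\langle(1,1),(1,1)\rangle=l_{22}$, so by \eqref{ope} the field of $[Y_2Y_2]$ is $\pm V_{2,2}$ plus a multiple of $V_{1,3}$. This gives \eqref{f1}.

For five particles the only minimal field is $V_{2,3}$. Since $\langle(1,1),(1,2)\rangle=l_{23}$, the field of $[Y_2Y_3]$ is $\pm V_{2,3}$.

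For six particles, $\langle(1,2),(1,2)\rangle=l_{33}$ shows that the field of $[Y_3Y_3]$ is $\pm V_{2,4}$. The product $\widehat Y_2\widehat Y_4$ has components with $\gamma=(2,4)$ and $(1,5)$, and only the first is minimal. This gives \eqref{f2}.

The products $\widehat Y_3\widehat Y_4$ and $\widehat Y_4\widehat Y_4$ have $\gamma=(2,5)$ and $(2,6)$. Neither is minimal, which gives \eqref{f3}.
\end{proof}

\subsection{Neutral amplitudes and the $q$-dimension}

Let $n=(n_1,n_2,n_3,n_4)$ be nonnegative integers with $\sum_jjn_j=N$. The {\it amplitude} of type $n$ of a state $F$ is the polynomial
\[
G_n(F)=\prod_{j=1}^4\prod_{r=1}^{n_j}Y_j(w_{j,r})\,F
\]
in the positions $w_{j,r}$ of the clusters. Give $Y_1,Y_2,Y_3,Y_4$ the weights $0,3,5,6$, and put
\[
\omega(n)=3n_2+5n_3+6n_4 .
\]
With these weights, each right-hand side in \eqref{f1} and \eqref{f2} is heavier than the left-hand side:
\[
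0<3,\qquad 3<5,\qquad 5<6,\qquad 6<8,\qquad 9<10 .
\]

Let $\cZ_N^k$ consist of those $F\in\cZ_N$ for which $G_n(F)=0$ whenever $\omega(n)>k$. This is a finite increasing filtration by graded subspaces. We have $\cZ_N^{-1}=0$, because $G_{(N,0,0,0)}(F)$ is $F$ itself, up to sign. The amplitudes with $\omega(n)=k$ together define an injective map on $\cZ_N^k/\cZ_N^{k-1}$.

Define exponents $m_{ij}=ij/\nu+\kappa_{ij}$, where
\begin{equation}\label{kappa}
(\kappa_{ij})=\begin{pmatrix}
\frac12&0&\frac12&0\\[2pt]
0&0&0&1\\[2pt]
\frac12&0&\frac12&1\\[2pt]
0&1&1&2
\end{pmatrix}.
\end{equation}
The $\kappa_{ij}$ are what remains of the $m_{ij}$ when the charge factors of \eqref{split} are removed.

\begin{lemma}\label{divis}
Let $F\in\cZ_N^k$ and $\omega(n)=k$. Then
\begin{equation}\label{factor}
G_n(F)=Q\prod_{(i,r)<(j,s)}(w_{i,r}-w_{j,s})^{m_{ij}},
\end{equation}
where the product is over all pairs of clusters, and $Q$ is a polynomial which is symmetric in each of the four groups of variables.
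\end{lemma}

\begin{proof}
The amplitude is divisible by $(w_{i,r}-w_{j,s})^{l_{ij}}$. Up to sign, the value of the quotient at $w_{i,r}=w_{j,s}$ is obtained by replacing these two operators by $[Y_iY_j]$.

Suppose that $[Y_iY_j]$ is one of the seven left-hand sides in Lemma~\ref{fusion}. Then this value is zero or a linear combination of Taylor coefficients of amplitudes of weight greater than $k$. Those amplitudes vanish, so the exponent rises to $l_{ij}+1$.

Exchanging two clusters of size $j$ multiplies the amplitude by $(-1)^{(p+1)j}$. For $i=j=1$ and $i=j=4$ the exponent $l_{jj}+1$ has the wrong parity, so it rises to $l_{jj}+2$.

Comparison with \eqref{lij} shows that the resulting exponents are the $m_{ij}$. Finally $m_{jj}\equiv(p+1)j$ modulo $2$ for every $j$, so $Q$ is symmetric in each group.
\end{proof}

Let $F$ in Lemma~\ref{divis} be homogeneous, with $G_n(F)\ne0$. Then $\deg F=\deg G_n(F)+\sum_jn_jd_j$. Substitute this in \eqref{level}, and expand $N^2$ as the square of the sum of the cluster sizes. The cross terms cancel the charge exponents $ij/\nu$ in \eqref{factor}. A single cluster of size $j$ contributes
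\[
d_j-\frac{j^2}{2\nu}+\frac{(p+2)j}2=\tfrac34,\ 0,\ -\tfrac14,\ 0\qquad\text{for }j=1,2,3,4 .
\]
Hence $h(F)=E(n)+\deg Q$, where
\begin{align}
E(n)&=\frac{3n_1-n_3}4+\sum_j\kappa_{jj}\binom{n_j}2+\sum_{i<j}\kappa_{ij}n_in_j\nonumber\\
&=\frac{(n_3-n_1)(n_3-n_1-2)}4+n_1n_3+n_4(n_2+n_3+n_4-1).\label{E}
\end{align}

Let $\cZ_{N,h}$ be the part of $\cZ_N$ of level $h$, and put $\dim_q\cZ_N=\sum_hq^h\dim\cZ_{N,h}$. Symmetric polynomials in $r$ variables have $q$-dimension $1/(q)_r$, where $(q)_r=(1-q)\cdots(1-q^r)$. Summing over the steps of the filtration, we obtain
\begin{equation}\label{bound}
\dim_q\cZ_N\ \le\sum_{n_1+2n_2+3n_3+4n_4=N}\frac{q^{E(n)}}{(q)_{n_1}(q)_{n_2}(q)_{n_3}(q)_{n_4}},
\end{equation}
coefficient by coefficient.

\begin{example}
For $N=3$ the right-hand side of \eqref{bound} is
\[
\frac{q^{15/4}}{(q)_3}+\frac{q^{3/4}}{(q)_1^2}+\frac{q^{-1/4}}{(q)_1}=q^{-1/4}\,\frac{1+q-q^3}{(q)_3}.
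\]
For $p=1$ the space $\cZ_3$ is the ideal of symmetric polynomials vanishing at $z_1=z_2=z_3$. It has generators of degrees $2$ and $3$, with one relation of degree $5$. So in this case \eqref{bound} is an equality.
\end{example}

\section{Zero modes}\label{sec:zero}

In this section we show that composite fermion states fill out the bound \eqref{bound} at low levels.

\subsection{Linear independence of composite fermion states}

Consider a combination
\begin{equation}\label{comb}
F=\sum_{a+b=N}\Psi^{P_{b-a}}_{a,b},
\end{equation}
and let $\delta=b-a$ be the largest index with $P_\delta\ne0$. Take a type $n$ with
\begin{equation}\label{type}
n_3+2n_4-n_1=\delta,\qquad\text{that is,}\qquad \sum_jn_j\,(1,j-1)=(a,b).
\end{equation}
The amplitude $G_n(F)$ is, up to sign, a sum of matrix elements of the product of the fields $\widehat Y_j(w_{j,r})$. Expand this product by \eqref{Y}. Every term other than $\prod V_{1,j-1}(w_{j,r})$ has a total index larger than $\delta$, so it contributes nothing. Write $s_{j,k}=\sum_rw_{j,r}^k$. By \eqref{ope} and \eqref{matrix},
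\begin{equation}\label{lower}
G_n(F)=\Pi\cdot P_\delta\Big(\sum_js_{j,k}\,;\ \sum_j(j-1)s_{j,k}\Big),
\end{equation}
where $\Pi$ is a nonzero product of differences of cluster positions.

Take the $P_\delta$ constant and let $m\ge2$. For $N=2m-1$ and $\delta=1$ we may use the type $(0,m-2,1,0)$. For $N=2m$ we may use $(0,m,0,0)$ if $\delta=0$, and $(0,m-2,0,1)$ if $\delta=2$. Then \eqref{lower} shows that
\begin{equation}\label{indep}
\Psi_{m-1,m}\ne0,\qquad \Psi_{m,m}\ \text{and}\ \Psi_{m-1,m+1}\ \text{are linearly independent}.
\end{equation}

\subsection{The densest zero modes}\label{sec:dense}

\begin{proof}[Proof of Theorem~\ref{main}]
In the second line of \eqref{E}, the first term is at least $-\frac14$ and the other two are nonnegative integers. So $E(n)\le0$ forces
\[
n_1=0,\qquad n_3\in\{0,1,2\},\qquad n_4(n_2+n_3+n_4-1)=0 .
\]
For $N=2m-1$ the only solution is $(0,m-2,1,0)$, with $E=-\frac14$. For $N=2m$ there are two solutions, both with $E=0$. One is $(0,m,0,0)$. The other is $(0,m-3,2,0)$ if $m\ge3$, and $(0,0,0,1)$ if $m=2$.

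By \eqref{bound}, there are no zero modes of degree less than $d_N$. In degree $d_N$ the dimension is at most one for odd $N$, and at most two for even $N$. By \eqref{incl} and \eqref{indep}, the subspace $K_N$ already has this dimension. This proves $(b)$.

The zero modes on the sphere form a representation of $SU(2)$. If it is nonzero, it contains a homogeneous $F\ne0$ with $L_z\le0$. By \eqref{level},
\[
h(F)=L_z+\frac N2\left(N_\phi-\frac N\nu+p+2\right).
\]
If $N_\phi<N/\nu-p-2$, the bracket is at most $-\frac12$. Then $h(F)\le-N/4<-\frac14$, which contradicts $(b)$.

Now let $N=2m$, with $N_\phi$ as in \eqref{flux}. Then $h=L_z$. By $(b)$ the representation has no negative weights, so all its weights are zero. Again by $(b)$, it is contained in the two-dimensional space $K_N$. It does not contain $\Psi_{m,m}$, which has degree $N_\phi+1$ in $z_1$ by \eqref{top} and \eqref{indep}. It does contain $\Phi_N$, which is nonzero by \eqref{sphere} and \eqref{indep}. This proves $(a)$.
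\end{proof}

\begin{remark}
For bosons at $\nu=2/3$, the computations of \cite{SFJJ} and Theorem~\ref{main} place the least number of particles needed in a parent interaction between five and eight. We have not determined it.
\end{remark}

\subsection{Edge states}

The edge of the Jain state is expected to carry two chiral bosons \cite{Wen}. The Hamiltonian \eqref{H} has exactly these edge states.

\begin{theorem}\label{edge}
Fix $h$. For all sufficiently large $N$, every zero mode of level $h$ in the plane lies in $M_N$, and has a unique expression of the form \eqref{comb} in which all terms have level $h$. In particular, $\dim\cZ_{N,h}$ is the coefficient of $q^h$ in
\begin{equation}\label{char}
\frac1{(q)_\infty^2}\sum_{\delta\equiv N\ (\mathrm{mod}\ 2)}q^{\delta(\delta-2)/4}.
\end{equation}
\end{theorem}

\begin{proof}
We begin with the upper bound. By \eqref{E}, the inequality $E(n)\le h$ bounds $n_1$, $n_3$ and $n_4$ in terms of $h$. If $n_4\ge1$, it also bounds $n_2$, and hence $N$. So for large $N$ only types with $n_4=0$ and large $n_2$ contribute to the coefficient of $q^h$ in \eqref{bound}. This coefficient then equals that of
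\begin{equation}\label{spinon}
\frac1{(q)_\infty}\sum_{\delta\equiv N\ (\mathrm{mod}\ 2)}q^{\delta(\delta-2)/4}\sum_{n_3-n_1=\delta}\frac{q^{n_1n_3}}{(q)_{n_1}(q)_{n_3}} .
\end{equation}
The inner sum equals $1/(q)_\infty$ for every integer $\delta$. This is the Durfee rectangle identity, which sorts partitions by the largest $n_1\times(n_1+\delta)$ rectangle in their diagram. Thus \eqref{spinon} equals \eqref{char}.

For the lower bound, consider the combinations \eqref{comb} in which each $P_\delta$ is homogeneous of weight $D_\delta=h-\delta(\delta-2)/4$. Only finitely many $\delta$ occur. For large $N$, the space of such families $(P_\delta)$ has the dimension given by \eqref{char}. By \eqref{incl}, it remains to show that a nonzero family gives $F\ne0$.

Let $\delta$ be the largest index with $P_\delta\ne0$. Choose
\[
n_4=0,\qquad n_3=\max(D_\delta,\delta),\qquad n_1=n_3-\delta,\qquad n_2=\tfrac12(N-n_1-3n_3).
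\]
For large $N$ this is a type satisfying \eqref{type}, with $n_2,n_3\ge D_\delta$. The power sums $s_{2,k}$ and $s_{3,k}$, $k\le D_\delta$, are then algebraically independent. Hence
\[
P_\delta\big(s_{1,k}+s_{2,k}+s_{3,k}\,;\ s_{2,k}+2s_{3,k}\big)\ne0,
\]
as one sees by setting all $w_{1,r}=0$. By \eqref{lower}, $F\ne0$.
\end{proof}

\begin{remark}
Formula \eqref{spinon} has the same structure as the $q$-dimension count of \cite{LOS}. The pair field $Y_2$ has neutral exponent zero with $Y_1$, $Y_2$ and $Y_3$, and it produces the factor $1/(q)_\infty$ of the charge current. The rest comes from the neutral parts of $Y_1$ and $Y_3$, whose mutual exponents all equal $\frac12$. They are counted like the two spinons in the level one character of $\widehat{sl}_2$ \cite{BPS,BLS}.
\end{remark}

\appendix

\section{States of two, three and four particles}

Here we prove Lemma~\ref{small}. For two particles at separation $r=z_1-z_2$, \eqref{L} and \eqref{bracket} give
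\begin{equation}\label{two}
[y,1]=2r^{p-1},\qquad [y,zy]=(1-\lambda)\,r^{p-1}.
\end{equation}
This proves the claims about $\Psi_{1,1}$ and $\Psi_{0,2}$.

Next consider
\[
\Psi_{1,2}=\pm[y,1,zy],\qquad \Phi_4=\pm\big[y,1,zy,z^2y-3z\big].
\]
We compute the part of lowest degree in the last two variables, and now write $r=z_{N-1}-z_N$. Expand the determinant along these two variables. An orbital $z^k$ has degree $k$, and $z^ky$ has degree $k-1$. So only the pairs of orbitals $(y,1)$ and $(y,zy)$ reach the lowest degree, which is $p-1$. They enter with opposite signs and with the values \eqref{two}. The result is
\[
\pm r^{p-1}\prod_{i\le N-2}z_i^{2p}
\]
times the bracket of the remaining $N-2$ particles, with two changes. The first three orbitals are replaced by the single orbital
\[
f=2zy-1+\lambda,
\]
and $2/z_i$ is added to the weight of the singleton $\{i\}$ in \eqref{L}.

For $N=3$ we have $z_1y_1\to2$. The lowest part of $\Psi_{1,2}$ is therefore
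\[
\pm(3+\lambda)\,r^{p-1}z_1^{2p}\ne0 .
\]

For $N=4$ put $x=z_1-z_2$ and $g=z^2y-3z$. The singleton weights give $z_1y_1\to3+z_2/x$ and $z_2y_2\to2-z_2/x$, so
\[
f_1\to5+\lambda+\frac{2z_2}x,\qquad f_2\to3+\lambda-\frac{2z_2}x,\qquad g_1\to\frac{z_1z_2}x,\qquad g_2\to-\frac{z_1z_2}x .
\]
They contribute $-(8+2\lambda)z_1z_2/x$ to $f_1g_2-f_2g_1$. The coefficient of $y_1y_2$ in this determinant is $-2z_1z_2x$, so the pair $\{1,2\}$ contributes $-2\lambda z_1z_2/x$. The lowest part of $\Phi_4$ is therefore
\[
\pm(8+4\lambda)\,r^{p-1}x^{p-1}(z_1z_2)^{2p+1}\ne0 .
\]

Thus $\Phi_4$ is a nonzero element of the span of $\Psi_{2,2}$ and $\Psi_{1,3}$, of degree at most $3p$ in $z_1$. By \eqref{top} and $\Psi_{1,2}\ne0$, the state $\Psi_{2,2}$ has degree $3p+1$ in $z_1$. Hence the span is two-dimensional.

\end{document}
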